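# A complete class theorem for posterior distributions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every dominated statistical experiment, every estimator is matched, at every parameter value, by the ordinary Bayes posterior of some proper prior. No testing, entropy, Kullback–Leibler or compactness condition is needed. It follows that minimax and adaptive minimax rates are posterior contraction rates, in every model and for every metric loss. We also obtain hierarchical priors that satisfy a Hellinger oracle inequality for arbitrary independent observations. We show that priors with the semiparametric Bernstein–von Mises property exist if and only if an efficient estimator exists. Finally, a fixed prior with everywhere consistent model selection exists if and only if a consistent selector exists.

## 1. Introduction

Han [15] proved oracle contraction rates for hierarchical priors under three conditions: locally Gaussian log-likelihood ratios, local entropy bounds, and conditions on the prior mass. Behind this result, and much of Bayesian nonparametrics, lies a more basic question: *can a posterior distribution always do what a frequentist procedure can do?*

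Hoffmann, Rousseau and Schmidt-Hieber [16, Question (I)] pose it for rates. Given an experiment and a loss, they ask for a generic prior whose posterior attains the minimax rate, and whether it can be made adaptive.

### Previous results

**Sufficient conditions.** The standard theory [25, 12, 13, 15] needs tests and prior mass on Kullback–Leibler neighbourhoods. Kleijn [17] replaces these neighbourhoods by a remote contiguity condition. Generic constructions of priors need bracketing entropy bounds [12, §3], or likelihood ratio conditions, verified in [16, §4] for white noise and density estimation. Under misspecification, Birgé's bounds for Bayes estimators [5] involve Kullback–Leibler approximation errors. Baraud and Birgé [2] obtain Hellinger errors by replacing the posterior with a different object.

**Results for most parameters.** If a good estimator exists, every prior gives a good posterior on a set of parameters of large prior probability [10, 21, 22]. The same holds for testing [17, §2]. These results say nothing about the exceptional set, where natural priors can fail [9].

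**Decision theory.** Wald's complete class theorem concerns decision rules, and a Bayes rule can be accurate while its posterior is widely spread. Ritov, Bickel, Gamst and Kleijn [22, §7] use combined loss functions to argue that priors giving both global and local minimax rates exist in principle. Ryabko [24] proves that discrete priors are asymptotically minimax for sequential prediction. Müller and Norets [19] use a fixed point theorem on finite parameter spaces to find priors whose credible sets have frequentist coverage.

**Efficiency.** Semiparametric Bernstein–von Mises (BvM) theorems [3, 6, 7, 20, 23] impose conditions on the prior and on the nuisance parameter. When these fail, the usual remedy is to correct the posterior or the functional [23, 28].

### What is new

Theorem 1 transfers any frequentist moment bound to a posterior, at all parameter values at once. It has four consequences.

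- **Theorem 2.** Every risk function is a posterior contraction rate. This answers the existence question of [16], including adaptation, for all dominated experiments and all pseudometric losses.
- **Theorem 3.** For independent observations, local entropy alone yields a hierarchical prior with oracle contraction, Gaussian tails and control of the model size. Misspecification is measured in Hellinger distance.
- **Theorem 4.** BvM priors exist if and only if an efficient estimator exists.
- **Theorem 5.** Rates that do not depend on the parameter, and consistent model selection, can be achieved by one prior that does not depend on the sample size.

These are existence theorems. The priors solve an explicit variational problem that depends on the procedure being matched. We make no claim about priors chosen in advance, or about computation.

### Conventions

The parameter set $\Theta$ is an arbitrary nonempty set. An *experiment* is a family $(P_\theta)_{\theta\in\Theta}$ with densities $p_\theta$ relative to a $\sigma$-finite measure $\mu$. Our priors are probability measures with countable support. The posterior is
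$$\Pi(\theta\mid x)=\frac{\Pi(\theta)p_\theta(x)}{p_\Pi(x)},\qquad p_\Pi=\sum_\theta\Pi(\theta)p_\theta .$$
Call $\Pi$ *dominating* if $p_\Pi>0$ holds $P_\theta$-almost surely for every $\theta$. The posterior is then unambiguously defined under every parameter. **All priors whose existence we assert are dominating.**

By the Halmos–Savage theorem [14], there is a countable $\Theta_0\subset\Theta$ such that every set that is null for all $\theta\in\Theta_0$ is null for all $\theta\in\Theta$. Any prior that charges each point of $\Theta_0$ is dominating.

For $q>1$ we write $q'=q/(q-1)$.

## 2. The transfer theorem

**Theorem 1.** *Consider countably many experiments with the same parameter set $\Theta$ and with observations $X^{(i)}$. Let $q>1$, let $g_i(\theta,\cdot)\ge0$ be measurable, and suppose that*
$$R(\theta):=\sum_i E_\theta\, g_i(\theta,X^{(i)})^q<\infty\qquad\text{for every }\theta .$$
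*Then for every $\varepsilon>0$ there is one prior $\Pi$, dominating in each experiment, such that*
$$\sum_i E_\theta\Big[\Big(\int g_i(\theta',X^{(i)})\,\Pi(d\theta'\mid X^{(i)})\Big)^q\Big]\le (q')^qR(\theta)+\varepsilon\qquad\text{for every }\theta\in\Theta. \tag{1}$$

By Jensen's inequality, every prior satisfies (1) on average over $\theta\sim\Pi$. We choose a prior that nearly minimises the average of the left side, and its first-order optimality condition gives (1) at each $\theta$. Perturbing an optimal mixture by a point mass is a familiar device in mixture likelihood theory [18].

**Proof.** Work on the disjoint union of the sample spaces, with the sum $\mu$ of the dominating measures. Write $p_\theta$ and $g$ for the functions defined piecewise on this union, so that $R(\theta)=\int g(\theta,\cdot)^qp_\theta\,d\mu$.

*Step 1: the functional.* For nonnegative $\pi\in\ell^1(\Theta)$ put
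$$m_\pi=\sum_\theta\pi(\theta)p_\theta,\qquad a_\pi=\sum_\theta\pi(\theta)g(\theta,\cdot)p_\theta,\qquad J(\pi)=\int F(a_\pi,m_\pi)\,d\mu\in[0,\infty].$$
Here $F(a,m)=a^q/m^{q-1}$ for $m>0$, and $F(0,0)=0$. The function $F$ is convex and positively homogeneous, hence subadditive. Jensen's inequality gives $J(\pi)\le\sum_\theta\pi(\theta)R(\theta)$.

The functional $J$ is lower semicontinuous in $\ell^1$. Indeed, suppose $\pi_k\to\pi$. Pass to a subsequence along which $J(\pi_k)$ tends to its lower limit and $\sum_k\|\pi_k-\pi\|_1<\infty$. Then $\sum_k|m_{\pi_k}-m_\pi|$ is integrable on each sample space, so $m_{\pi_k}\to m_\pi$ almost everywhere. Fatou's lemma for sums gives $\liminf a_{\pi_k}\ge a_\pi$. Hence $\liminf F(a_{\pi_k},m_{\pi_k})\ge F(a_\pi,m_\pi)$ almost everywhere, and Fatou's lemma for integrals gives the claim.

*Step 2: the prior.* Let $\Theta_0$ be the union of the Halmos–Savage sets of the experiments. Choose weights $\pi_0$, positive exactly on $\Theta_0$, with $\sum\pi_0(\theta)(1+R(\theta))<\infty$. The set
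$$K=\{\pi\in\ell^1(\Theta):\pi\ge\pi_0\}$$
is a complete metric space. On it, $J$ is nonnegative, lower semicontinuous, and finite at $\pi_0$.

Let $\eta=\varepsilon/q'$. Ekeland's variational principle [11] gives $\pi\in K$ with $J(\pi)<\infty$ and
$$J(\tilde\pi)\ge J(\pi)-\eta\|\tilde\pi-\pi\|_1\qquad\text{for all }\tilde\pi\in K. \tag{2}$$
Set $\Pi=\pi/\|\pi\|_1$. This prior is dominating, and the posterior mean of $g$ is $\sigma=a_\pi/m_\pi$.

*Step 3: the first variation.* Fix any $\theta\in\Theta$ and write $g=g(\theta,\cdot)$. For $t>0$ define
$$u_t=\frac{F(a_\pi+tgp_\theta,\ m_\pi+tp_\theta)-F(a_\pi,m_\pi)}{t}.$$
Applying (2) to $\pi+t\delta_\theta$ gives $\int u_t\,d\mu\ge-\eta$. Subadditivity gives $u_t\le g^qp_\theta$, and this upper bound is integrable. By convexity, as $t\downarrow0$ the functions $u_t$ decrease on $\{m_\pi>0\}$ to
$$u_0=p_\theta\big(q\sigma^{q-1}g-(q-1)\sigma^q\big).$$
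On $\{m_\pi=0\}$ we have $p_\theta=0$ almost everywhere, so $u_t=0$ there. Monotone convergence yields $\int u_0\,d\mu\ge-\eta$.

Young's inequality gives $q\sigma^{q-1}g\le(q-1)c\,\sigma^q+c^{1-q}g^q$ for every $c>0$. Taking $c=1/q'$, we get
$$\sigma^qp_\theta/q'\le(q')^{q-1}g^qp_\theta-u_0 .$$
Integrating gives $\int\sigma^qp_\theta\,d\mu\le(q')^qR(\theta)+q'\eta$, which is (1). ∎

## 3. Every risk function is a contraction rate

Let $(D,d)$ be a pseudometric space and let $\psi:\Theta\to D$ be the quantity of interest. An *estimator* is a map $T$ from the sample space to $D$ such that $d(T,\psi(\theta))$ is measurable for each $\theta$. Inside $d$ we write $\theta$ for $\psi(\theta)$. Put
$$\rho_b(\theta)=\big(E_\theta\, d(T,\theta)^b\big)^{1/b}.$$

**Theorem 2.** *Fix an experiment, an estimator $T$ and $\varepsilon>0$. In each of the following cases there is a prior for which the stated bound holds at every $\theta\in\Theta$.*

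*(a) If $q>1$ and $\rho_q$ is finite everywhere, then*
$$\Big\|\int d(\theta',\theta)\,\Pi(d\theta'\mid X)\Big\|_{L^q(P_\theta)}\le(1+q')\rho_q(\theta)+\varepsilon .$$

*(b) If $b>0$ and $\rho_b$ is finite everywhere, then for all $M>0$,*
$$E_\theta\,\Pi\big(\theta':d(\theta',\theta)>2M(\rho_b(\theta)\vee\varepsilon)\mid X\big)\le4M^{-b/2}.$$

*(c) If $r>0$, $q>1$ and $\alpha(\theta)=P_\theta(d(T,\theta)>r)$, then*
$$E_\theta\,\Pi\big(\theta':d(\theta',\theta)>2r\mid X\big)\le\alpha(\theta)+q'\alpha(\theta)^{1/q}+\varepsilon .$$

**Proof.** In each case we apply Theorem 1 to one experiment, write $\sigma$ for the posterior mean of $g$, and use $d(\theta',\theta)\le d(T,\theta')+d(T,\theta)$.

(a) Take $g(\theta,x)=d(T(x),\theta)$ and additive error $\varepsilon^q$. The integral is at most $\sigma+d(T,\theta)$, and $\|\sigma\|_q\le q'\rho_q(\theta)+\varepsilon$.

(b) Take $g=d(T,\theta)^{b/2}$, exponent $2$ and additive error $\varepsilon^b$. With $\rho=\rho_b(\theta)\vee\varepsilon$ we get $E_\theta\sigma^2\le5\rho^b$. By Markov's inequality, the left side is at most
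$$(M\rho)^{-b/2}\big(E_\theta\, d(T,\theta)^{b/2}+E_\theta\sigma\big)\le(1+\sqrt5)M^{-b/2}.$$

(c) Take $g=\mathbf 1\{d(T,\theta)>r\}$ and additive error $\varepsilon^q$. The posterior probability is at most $g(\theta,X)+\sigma$. ∎

The constant in (a) is $3$ for $q=2$ and tends to $2$ as $q\to\infty$. No constant below $2$ is possible. To see this, let $\Theta$ be $N$ coordinate vectors of $\ell^1$, let all $P_\theta$ coincide, and let $T=0$. Then $\rho_q=1$, while for any prior some $\theta$ has posterior mean distance at least $2(1-1/N)$.

**Corollary (adaptation).** *For each $n$, consider any experiment, any pseudometric $d_n$, and any family of classes $(\Theta_\beta)$ covering $\Theta$. Suppose that $\inf_\beta r_n(\beta)>0$ and that, for some $b>0$,*
$$\sup_{\theta\in\Theta_\beta}E_\theta\, d_n(T_n,\theta)^b\le r_n(\beta)^b\qquad\text{for all }\beta .$$
*Then there are priors $\Pi_n$, not depending on $\beta$, such that for all $M>0$,*
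$$\sup_\beta\sup_{\theta\in\Theta_\beta}E_\theta\,\Pi_n\big(\theta':d_n(\theta',\theta)>2Mr_n(\beta)\mid X\big)\le4M^{-b/2}.$$

This is part (b) with $\varepsilon=\inf_\beta r_n(\beta)$. The bound tends to zero for any $M=M_n\to\infty$. If the hypothesis holds with $b=b_n\to\infty$, the fixed multiple $M=2$ suffices.

No logarithmic factor is lost. The corollary covers supremum norms, inverse problems, nonsmooth functionals and dependent data alike.

## 4. An oracle inequality from entropy alone

Let $X_1,\dots,X_n$ be independent, where $X_i$ has density $f_i$ relative to a $\sigma$-finite measure $\mu_i$. Let $\mathcal D$ be the set of all such tuples $f=(f_1,\dots,f_n)$, and put
$$H^2(f,s)=\sum_{i=1}^n\int(\sqrt{f_i}-\sqrt{s_i})^2\,d\mu_i .$$
For i.i.d. data, $H^2$ is $2n$ times the squared Hellinger distance. Balls $B(s,r)$ are closed $H$-balls.

Let $(\mathcal F_m)_{m\in\mathcal M}$ be countably many nonempty subsets of $\mathcal D$, not necessarily nested. Let $D_m\ge1$ satisfy $\sum_me^{-D_m}\le1$ and the following local entropy condition.

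**(E)** For all $s\in\mathcal F_m$ and $r\ge\sqrt{D_m}$, the set $\mathcal F_m\cap B(s,2r)$ is covered by at most $e^{D_m}$ balls of radius $r$ centred in $\mathcal F_m$.

Define
$$\Gamma(f,m)=\inf_{s\in\mathcal F_m}H^2(f,s)+D_m,\qquad\Gamma(f)=\inf_m\Gamma(f,m).$$

**Theorem 3.** *There are absolute constants $c,C>0$ with the following property. For every nonempty $\mathcal P\subset\mathcal D$ there is a prior on $\mathcal P\times\mathcal M$ such that, for every $f\in\mathcal P$ and $y\ge0$,*
$$E_f\,\Pi\Big((f',m'):\ H^2(f',f)+\Gamma(f',m')>C\,\Gamma(f)+y\ \Big|\ X\Big)\le e^{-cy}.$$

The prior draws a model index $m'$ and then a density $f'$, and the likelihood depends only on $f'$. The theorem gives contraction at the oracle rate with Gaussian tails. It also shows that the selected dimension $D_{m'}$, and the squared distance from $f'$ to the selected model, are at most of order $\Gamma(f)$. These are the analogues of goals (G1) and (G2) of [15].

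One may take $\mathcal P=\bigcup_m\mathcal F_m$. One may also take $\mathcal P=\mathcal D$, which allows arbitrary misspecification.

**Proof.** Steps 1–3 build an estimator by Birgé's method [4], using the test function of Baraud and Birgé [1]. We include them for completeness. Step 4 transfers its guarantee to a posterior. Let $a=1/180$.

*Step 1: tests.* For $s,t\in\mathcal D$ let $\varphi_i=(\sqrt{t_i}-\sqrt{s_i})/(\sqrt{t_i}+\sqrt{s_i})$, with $0/0=0$. Put
$$S(s,t)=\sum_i\Big[\varphi_i(X_i)-\tfrac12\int\varphi_i(s_i+t_i)\,d\mu_i\Big]=-S(t,s).$$
Write $H=H(s,t)$, and let integrals and $L^2$ norms include the sum over $i$. Then $\int\varphi(t-s)=H^2$, $\|\varphi\sqrt s\|\le H$ and $|\varphi|\le1$.

Suppose $H(f,s)\le H/10$. Then $\|\varphi\sqrt f\|\le1.1H$, and
$$\Big|\int\varphi(f-s)\Big|\le H(f,s)\big(\|\varphi\sqrt f\|+\|\varphi\sqrt s\|\big)\le0.21H^2 .$$
So $E_fS\le-0.29H^2$ and $\operatorname{Var}_fS\le1.21H^2$. Independence and the bound $e^u\le1+u+u^2$ for $|u|\le1$ give
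$$E_f\,e^{S(s,t)/10}\le e^{-0.029H^2+0.0121H^2}\le e^{-3aH^2}. \tag{3}$$

*Step 2: nets.* Let $R_m^2=16D_m/a$. Let $N_m$ be a maximal subset of $\mathcal F_m$ with pairwise distances greater than $R_m$.

Fix $s\in\mathcal D$ and an integer $j\ge0$. The set $N_m\cap B(s,2^jR_m)$ lies in a ball of radius $2^{j+1}R_m$ centred in $\mathcal F_m$. Applying (E) $j+2$ times covers it by at most $e^{(j+2)D_m}$ balls of radius $R_m/2$. Each of these contains at most one point of $N_m$. In particular $N_m$ is countable. Summing over dyadic shells,
$$\sum_m\sum_{t\in N_m}e^{-a(H^2(s,t)+R_m^2)}\le\sum_m\sum_{j\ge0}e^{(j+2-4^{j+1})D_m}\le\sum_me^{-D_m}\le1. \tag{4}$$

*Step 3: the estimator.* Let $U=\{(s,m):s\in N_m\}$. Say that $(t,l)$ *beats* $(s,m)$ if $S(s,t)/10\ge a(R_l^2-R_m^2)$. Of any two elements of $U$, one beats the other. Put
$$\Delta(s,m)=\sup\{H(s,t):(t,l)\text{ beats }(s,m)\}.$$
Let $(T,\hat m)$ be the first element, in a fixed enumeration of $U$, with $\Delta\le\inf_U\Delta+1$. Then for every $(s,m)\in U$,
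$$H(T,s)\le\max\{\Delta(T,\hat m),\Delta(s,m)\}\le\Delta(s,m)+1 .$$

Given $f$ and $m$, choose $s\in N_m$ with $H(f,s)\le H(f,\mathcal F_m)+2R_m$. Put $r_0=\max\{10H(f,s),R_m\}$. For $r\ge r_0$, (3) and (4) give
$$P_f(\Delta(s,m)>r)\le\sum_{(t,l):H(s,t)>r}e^{-3aH^2(s,t)+aR_m^2-aR_l^2}\le e^{-ar^2}.$$
Thus $Y=(\Delta(s,m)-r_0)_+$ satisfies $E_fe^{aY^2/2}\le2$. Also $H(T,f)\le C_0\sqrt{\Gamma(f,m)}+Y$ for an absolute constant $C_0$. Set $b=a/8$, optimise over $m$, and use $\Gamma(f)\ge1$. This gives an absolute constant $C_1$ with
$$E_f\,e^{2bH^2(T,f)}\le e^{C_1\Gamma(f)}. \tag{5}$$

*Step 4: the prior.* Apply Theorem 1 on $\Theta=\mathcal P\times\mathcal M$, with $q=2$, $\varepsilon=1$ and
$$g((f,m),x)=\exp\{bH^2(T(x),f)+b\Gamma(f,m)\}.$$
By (5), the posterior mean $\sigma$ of $g$ satisfies $E_f\sigma^2\le4e^{C_1\Gamma(f)+2b\Gamma(f,m)}+1$ for every $m$. The left side does not depend on $m$, so
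$$E_f\sigma^2\le5e^{(C_1+2b)\Gamma(f)}.$$
Let $c=b/2$. Since $H^2(f',f)\le2H^2(T,f')+2H^2(T,f)$,
$$\int e^{c[H^2(f',f)+\Gamma(f',m')]}\,\Pi(df',dm'\mid X)\le\sigma\,e^{bH^2(T,f)}.$$
By Cauchy–Schwarz and (5), the right side has expectation at most $e^{cC\Gamma(f)}$ for an absolute constant $C$. Markov's inequality completes the proof. ∎

Under misspecification the prior must be allowed to leave the models. Take the i.i.d. model $\{\mathrm U[0,1],\mathrm U[0,2]\}$ and the true law $(1-\eta)\mathrm U[0,1]+\eta\,\mathrm U[1,2]$, with $\eta=(\log n)/n$. Then $\Gamma(f)=O(\log n)$. With probability at least $1-1/n$, some observation exceeds $1$. A posterior on the model is then either undefined or concentrated at $\mathrm U[0,2]$, where $H^2$ is of order $n$.

## 5. Efficient estimation is equivalent to Bernstein–von Mises

Let $X_1,X_2,\dots$ be i.i.d. from $P_\theta$, and let $\psi:\Theta\to\mathbb R^k$. We use the standard definitions [27, Ch. 25].

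The map $\psi$ is *differentiable at* $\theta$ if there are a linear space $\mathcal T_\theta$ of mean-zero functions in $L^2(P_\theta)$, and a function $\tilde\psi_\theta$ with coordinates in the closure of $\mathcal T_\theta$, such that the following holds. For each $s\in\mathcal T_\theta$ there is a path $\theta_t$ in $\Theta$ along which, as $t\downarrow0$,
$$\frac{\sqrt{p_{\theta_t}}-\sqrt{p_\theta}}t\to\tfrac12s\sqrt{p_\theta}\ \text{ in }L^2(\mu),\qquad\frac{\psi(\theta_t)-\psi(\theta)}t\to E_\theta[\tilde\psi_\theta s].$$
Put $V_\theta=E_\theta[\tilde\psi_\theta\tilde\psi_\theta^\top]$ and $\hat\psi_{n,\theta}=\psi(\theta)+n^{-1}\sum_{i\le n}\tilde\psi_\theta(X_i)$. Estimators $T_n$ are *efficient at* $\theta$ if $T_n=\hat\psi_{n,\theta}+o_{P_\theta}(n^{-1/2})$.

Let $d_{BL}(P,Q)$ be the supremum of $|Pu-Qu|$ over $1$-Lipschitz functions $u:\mathbb R^k\to[0,1]$. Priors $\Pi_n$ have the *BvM property at* $\theta$ if the posterior law of $\sqrt n(\psi(\theta')-\hat\psi_{n,\theta})$ converges to $N(0,V_\theta)$ in $d_{BL}$, in $P_\theta$-probability.

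**Theorem 4.** *Let $\Theta_*\subset\Theta$ be any set of points at which $\psi$ is differentiable. The following are equivalent.*

1. *Some sequence of estimators is efficient at every $\theta\in\Theta_*$.*
2. *Some sequence of priors on $\Theta$ has the BvM property at every $\theta\in\Theta_*$.*

The priors do not depend on the data, and the posterior is not corrected. When $k=1$ and $V_\theta>0$, their equal-tailed credible intervals are therefore asymptotically exact and efficient confidence intervals.

**Proof.** If (2) holds, the coordinatewise posterior median is efficient. Assume (1), with estimators $T_n$. The idea is to apply Theorem 1 to an experiment whose parameters are themselves priors.

*Step 1: an observable target.* For $n\ge4$ let $m=\lfloor\sqrt n\rfloor$, and form $\lfloor n/(2m)\rfloor$ pairs of disjoint blocks of $m$ observations. Let $T_m^{(j)}$ be the estimate from block $j$. Let $Q_n(x)$ be the empirical distribution of the vectors
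$$\sqrt{m/2}\,\big(T_m^{(2j)}-T_m^{(2j-1)}\big).$$
Under $\theta\in\Theta_*$ these vectors are i.i.d., their common law tends to $N(0,V_\theta)$, and their number tends to infinity. Hence $d_{BL}(Q_n,N(0,V_\theta))\to0$ in probability.

*Step 2: the prior.* For a prior $\nu$, let $p^n_\nu$ be the marginal density of the sample, and let $E_\nu$ denote expectation under it. Let $L_\nu(x)$ be the posterior law of $\sqrt n(\psi(\theta')-T_n(x))$. Put
$$G_n(\nu,x)=d_{BL}(L_\nu(x),Q_n(x))\in[0,1],$$
with the value $0$ where the posterior is undefined.

Apply Theorem 1 to the experiment $(p^n_\nu)$ indexed by all finitely supported priors $\nu$, with $g=G_n^k$, $q=2$ and $\varepsilon=1/n$. This gives a prior $\pi$ on such priors. Set $\Pi_n=\sum_\nu\pi(\nu)\nu$, which is a dominating prior on $\Theta$. Bayes' rule gives
$$L_{\Pi_n}(x)=\sum_\nu\pi(\nu\mid x)L_\nu(x).$$
Since $d_{BL}(\cdot,Q)^k$ is convex, $G_n(\Pi_n,x)^k$ is at most the posterior mean of $g$. Therefore
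$$E_\nu\,G_n(\Pi_n,X)^{2k}\le4E_\nu\,G_n(\nu,X)^{2k}+1/n\quad\text{for every finitely supported }\nu. \tag{6}$$
The comparison prior $\nu$ in (6) may depend on the true parameter.

Fix $\theta\in\Theta_*$. By Step 1 and efficiency, it suffices to prove that
$$\Lambda:=\limsup_nE_\theta\,G_n(\Pi_n,X)^{2k}=0 .$$
If $\tilde\psi_\theta=0$, this follows from (6) with $\nu=\delta_\theta$. Otherwise write $\tilde\psi_\theta=Be$, where $e=(e_1,\dots,e_r)^\top$ is an orthonormal basis of the span of its coordinates. Then $1\le r\le k$ and $V_\theta=BB^\top$. Let $Z_n=n^{-1/2}\sum_ie(X_i)$ and $\gamma=N(0,I_r)$.

*Step 3: local comparison priors.* Along a path with score $s$, the log-likelihood ratio of $\theta_{1/\sqrt n}$ to $\theta$ equals
$$n^{-1/2}\sum_is(X_i)-\tfrac12E_\theta s^2+o_{P_\theta}(1)$$
by [27, Lemma 25.14]. For $h\in\mathbb R^r$, approximate $h^\top e$ in $L^2(P_\theta)$ by elements of $\mathcal T_\theta$. A diagonal argument then gives $\theta_{n,h}\in\Theta$ with
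$$\log\frac{p^n_{\theta_{n,h}}}{p^n_\theta}=h^\top Z_n-\tfrac12|h|^2+o_{P_\theta}(1),\qquad\sqrt n\big(\psi(\theta_{n,h})-\psi(\theta)\big)\to Bh. \tag{7}$$
By efficiency, $\sqrt n(\psi(\theta_{n,h})-T_n)=B(h-Z_n)+o_{P_\theta}(1)$.

For a probability measure $\tau$ on $\mathbb R^r$, consider the Gaussian model $h\sim\tau$, $z\mid h\sim N(h,I_r)$. Define
$$\ell_\tau(z)=\int e^{h^\top z-|h|^2/2}\,\tau(dh),\qquad\kappa_\tau(z)=d_{BL}\big(\operatorname{Law}(B(h-z)\mid z),\,N(0,V_\theta)\big).$$

Let $\tau$ have finite support, and let $\nu_n$ be its image under $h\mapsto\theta_{n,h}$. By (7) and Step 1,
$$p^n_{\nu_n}/p^n_\theta=\ell_\tau(Z_n)+o_{P_\theta}(1),\qquad G_n(\nu_n,X)=\kappa_\tau(Z_n)+o_{P_\theta}(1).$$
By Le Cam's first and third lemmas [27, Ch. 6], the sample law under $\theta_{n,h}$ is contiguous to that under $\theta$, and under it $Z_n$ converges in law to $N(h,I_r)$. As $\kappa_\tau$ is bounded and continuous,
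$$E_{\nu_n}G_n(\nu_n,X)^{2k}\to\int\kappa_\tau^{2k}\ell_\tau\,d\gamma .$$
For any statistic $0\le W\le1$ and any $c>0$,
$$E_\theta W\le P_\theta(p^n_{\nu_n}/p^n_\theta<c)+c^{-1}E_{\nu_n}W.$$
Taking $W=G_n(\Pi_n,X)^{2k}$ and using (6), we obtain
$$\Lambda\le\gamma(\ell_\tau\le c)+\frac4c\int\kappa_\tau^{2k}\ell_\tau\,d\gamma. \tag{8}$$

*Step 4: flattening the comparison prior.* Fix $A>1$ and let $\tau_A=N(0,(A-1)I_r)$. Then $\ell_{\tau_A}\,d\gamma=N(0,AI_r)$ and $\ell_{\tau_A}\ge A^{-r/2}$. The conditional law of $h-z$ is $N(-z/A,(1-1/A)I_r)$, so
$$\kappa_{\tau_A}(z)\le\|B\|\,\frac{|z|+\sqrt r}A,\qquad\int\kappa_{\tau_A}^{2k}\ell_{\tau_A}\,d\gamma\le C_{k,B}A^{-k}.$$
Take $c=A^{-r/2}/2$ in (8), and let finitely supported $\tau$ converge weakly to $\tau_A$. For each $z$, the map $h\mapsto e^{h^\top z-|h|^2/2}$ is bounded and continuous. Hence $\ell_\tau\to\ell_{\tau_A}$ and $\kappa_\tau\to\kappa_{\tau_A}$ pointwise. By Scheffé's lemma, $\ell_\tau\to\ell_{\tau_A}$ also in $L^1(\gamma)$. The first term of (8) therefore vanishes in the limit, and
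$$\Lambda\le8C_{k,B}A^{r/2-k}\le8C_{k,B}A^{-k/2}.$$
Letting $A\to\infty$ gives $\Lambda=0$. ∎

**Example.** Let $X_i$ have density $f(x-\xi)$, where $f$ is an unknown symmetric density. Diaconis and Freedman [9] showed that natural Bayes procedures for the centre of symmetry can be inconsistent. The BvM theorem of [8] for symmetric errors requires regularity conditions on $f$.

If $f$ has finite Fisher information $I_f$, then $\xi$ is differentiable, with $\mathcal T_\theta$ spanned by the location score and $V_\theta=1/I_f$. Stone's estimator [26] is efficient at every such point. Theorem 4 therefore gives priors with the BvM property at *every* symmetric density of finite Fisher information.

## 6. One prior for all sample sizes

The priors above may depend on $n$, as do those of [12, 15, 16]. The sum over experiments in Theorem 1 also gives results for a fixed prior.

**Theorem 5.** *Let $X^{(n)}$, $n\ge1$, be observations defined on a common space, each forming a dominated experiment with parameter set $\Theta$. Let $T_n$ be estimators and let $r_n>0$.*

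*(a) If $\sum_nP_\theta(d(T_n,\theta)>r_n)<\infty$ for every $\theta$, there is one prior $\Pi$ such that, for every $\theta$,*
$$\Pi\big(\theta':d(\theta',\theta)>2r_n\mid X^{(n)}\big)\to0\qquad P_\theta\text{-almost surely.}$$

*(b) Suppose that $X^{(n)}$ is an i.i.d. sample of size $n$. Suppose only that, for each $\theta$, we have $P_\theta(d(T_n,\theta)>r_n)\le1/4$ for all large $n$. Then the same conclusion holds with $r_n$ replaced by $r_{m_n}$, where $m_n=\lfloor n/\lceil16\log n\rceil\rfloor$.*

**Proof.** Suppose that $C_n=C_n(X^{(n)})\subset\Theta$ satisfy $\sum_nP_\theta(\theta\notin C_n)<\infty$ for every $\theta$. Theorem 1 with $g_n=\mathbf 1\{\theta\notin C_n\}$ gives one prior with
$$\sum_nE_\theta\big[\Pi(C_n^c\mid X^{(n)})^2\big]<\infty\qquad\text{for every }\theta .$$
So $\Pi(C_n\mid X^{(n)})\to1$ almost surely. By Borel–Cantelli, $\theta\in C_n$ eventually, almost surely. It remains to find such sets with the required diameter.

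For (a), take $C_n=\{\theta':d(T_n,\theta')\le r_n\}$.

For (b) and large $n$, compute $T_{m_n}$ on each of $k_n=\lceil16\log n\rceil$ disjoint blocks. Let $C_n$ consist of the points within $r_{m_n}$ of more than half of these estimates. Any two majorities intersect, so $C_n$ has diameter at most $2r_{m_n}$. For each $\theta$ and all large $n$, Hoeffding's inequality gives $P_\theta(\theta\notin C_n)\le e^{-k_n/8}\le n^{-2}$. ∎

The following statements hold at every parameter, with no exceptional set of the kind allowed in [10, 17].

**Corollary.** *Consider any dominated i.i.d. model.*

*(i) Let $(\Theta_j)$ be a countable partition of $\Theta$. There is a prior with $\Pi(\Theta_j\mid X^{(n)})\to1$ almost surely, for every $j$ and every $\theta\in\Theta_j$, if and only if some selector $\hat j_n$ is consistent in probability at every $\theta$.*

*(ii) If the sample space is a separable metric space, there is a prior on the model whose posterior is almost surely weakly consistent at every $\theta$.*

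**Proof.** (i) Given a consistent selector, apply Theorem 5(b) to the model index, with the discrete metric and $r_n=1/2$. Conversely, the posterior mode of the index is a consistent selector.

(ii) Choose continuous $[0,1]$-valued functions $u_j$ such that $d(P,Q)=\sum_{j\ge1}2^{-j}|Pu_j-Qu_j|$ metrises weak convergence. The empirical measure has mean error at most $1/(2\sqrt n)$. Apply Theorem 5(b) with $r_n=2/\sqrt n$. ∎

We have not determined whether the adaptive rates of Theorems 2 and 3, or the BvM property of Theorem 4, can always be attained by a prior that does not depend on $n$.

## References

1. Y. Baraud and L. Birgé. Rho-estimators revisited: general theory and applications. *Ann. Statist.* 46 (2018).
2. Y. Baraud and L. Birgé. Robust Bayes-like estimation: rho-Bayes estimation. *Ann. Statist.* 48 (2020).
3. P. J. Bickel and B. J. K. Kleijn. The semiparametric Bernstein–von Mises theorem. *Ann. Statist.* 40 (2012).
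4. L. Birgé. Model selection via testing: an alternative to (penalized) maximum likelihood estimators. *Ann. Inst. H. Poincaré Probab. Statist.* 42 (2006).
5. L. Birgé. About the non-asymptotic behaviour of Bayes estimators. *J. Statist. Plann. Inference* 166 (2015).
6. I. Castillo. A semiparametric Bernstein–von Mises theorem for Gaussian process priors. *Probab. Theory Related Fields* 152 (2012).
7. I. Castillo and J. Rousseau. A Bernstein–von Mises theorem for smooth functionals in semiparametric models. *Ann. Statist.* 43 (2015).
8. M. Chae, Y. Kim and B. J. K. Kleijn. The semi-parametric Bernstein–von Mises theorem for regression models with symmetric errors. arXiv:1607.04367.
9. P. Diaconis and D. Freedman. On the consistency of Bayes estimates. *Ann. Statist.* 14 (1986).
10. J. L. Doob. Application of the theory of martingales. In *Le Calcul des Probabilités et ses Applications*, CNRS (1949).
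11. I. Ekeland. On the variational principle. *J. Math. Anal. Appl.* 47 (1974).
12. S. Ghosal, J. K. Ghosh and A. W. van der Vaart. Convergence rates of posterior distributions. *Ann. Statist.* 28 (2000).
13. S. Ghosal and A. W. van der Vaart. Convergence rates of posterior distributions for non-i.i.d. observations. *Ann. Statist.* 35 (2007).
14. P. R. Halmos and L. J. Savage. Application of the Radon–Nikodym theorem to the theory of sufficient statistics. *Ann. Math. Statist.* 20 (1949).
15. Q. Han. Oracle posterior contraction rates under hierarchical priors. *Electron. J. Stat.* 15 (2021).
16. M. Hoffmann, J. Rousseau and J. Schmidt-Hieber. On adaptive posterior concentration rates. *Ann. Statist.* 43 (2015).
17. B. J. K. Kleijn. On the frequentist validity of Bayesian limits. arXiv:1611.08444.
18. B. G. Lindsay. The geometry of mixture likelihoods: a general theory. *Ann. Statist.* 11 (1983).
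19. U. K. Müller and A. Norets. Coverage inducing priors in nonstandard inference problems. *J. Amer. Statist. Assoc.* 111 (2016).
20. K. Ray and A. W. van der Vaart. Semiparametric Bayesian causal inference. *Ann. Statist.* 48 (2020).
21. Y. Ritov. From Thomas Bayes to big data: on the feasibility of being a subjective Bayesian. arXiv:2508.01642.
22. Y. Ritov, P. J. Bickel, A. C. Gamst and B. J. K. Kleijn. The Bayesian analysis of complex, high-dimensional models: can it be CODA? *Statist. Sci.* 29 (2014).
23. P. Rosa. Semiparametric Bernstein–von Mises theorems from Stein's method. arXiv:2609.37939.
24. D. Ryabko. On asymptotic and finite-time optimality of Bayesian predictors. *J. Mach. Learn. Res.* 20 (2019).
25. L. Schwartz. On Bayes procedures. *Z. Wahrsch. Verw. Gebiete* 4 (1965).
26. C. J. Stone. Adaptive maximum likelihood estimators of a location parameter. *Ann. Statist.* 3 (1975).
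27. A. W. van der Vaart. *Asymptotic Statistics*. Cambridge University Press (1998).
28. A. Yiu, E. Fong, C. Holmes and J. Rousseau. Semiparametric posterior corrections. *J. R. Stat. Soc. Ser. B* (2025).
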